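\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{que}[thm]{Question}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\as}{\operatorname{ast}}
\def\w{\widetilde}

\begin{document}
\title{$B$-rigidity of simplicial $2$-spheres up to puzzle moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moment-angle manifolds of two simplicial $2$-spheres have isomorphic cohomology rings exactly when the spheres are related by puzzle moves, and hence exactly when the manifolds are diffeomorphic. This settles a conjecture of Bosio. We also show that cohomological rigidity fails for moment-angle manifolds of polytopes of high dimension.
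\end{abstract}
\maketitle

\section{Introduction}
Throughout, $K$ is a finite simplicial complex with vertex set $V=V(K)$, and $\kk$ is a field.

The moment-angle complex $\ZZ_K$ is a manifold when $K$ is a sphere, and it is smooth when $K$ bounds a simplicial polytope. Two problems of toric topology concern the information carried by its cohomology ring. The first goes back to Buchstaber \cite{B08}. Taking a cone over $K$ does not change this ring, so cones are excluded.

\begin{que}\label{q:1}
For which $K$ is every complex $K'$ that is not a cone, and has $H^*(\ZZ_{K'})\cong H^*(\ZZ_K)$ as graded rings, isomorphic to $K$?
\end{que}

Such a $K$ is called \emph{$B$-rigid}. The second is the cohomological rigidity problem.

\begin{que}\label{q:2}
Does the graded cohomology ring determine a moment-angle manifold up to homeomorphism, among moment-angle manifolds?
\end{que}

Fan, Ma and Wang \cite{FMW15} proved that flag $2$-spheres without $4$-belts are $B$-rigid; see also \cite{BEMPP}. In \cite{FMW24} they extended this, for bigraded isomorphisms, to flag spheres of any dimension that satisfy a separable circuit condition. Erokhovets \cite{E20} proved $B$-rigidity for barycentric subdivisions of boundaries of $3$-polytopes. These belong to the \emph{almost Pogorelov} class of flag $2$-spheres in which every $4$-belt is a vertex link. For that whole class he reports an announcement, without details, of a bigraded version. Fan and Wang \cite{FW} showed that the ring of a $2$-sphere determines the rings of its connected summands modulo their top classes. In the other direction, Bosio \cite{Bo} found moves on $K$ that preserve $\ZZ_K$. He conjectured that two $2$-spheres are related by these moves whenever their manifolds admit a diffeomorphism respecting the bigrading of cohomology. Question~\ref{q:2} is recorded as open in \cite{FMW24}, in both its graded and its bigraded form. Its analogue for toric manifolds was recently answered negatively \cite{FGIL}.

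We answer both questions for all simplicial $2$-spheres (Theorem~\ref{thm:main} and Corollary~\ref{cor:rigid}). In particular, Bosio's conjecture holds even if only a graded ring isomorphism is assumed. We then show that the answer to Question~\ref{q:2} is negative in general, even for polytopes and bigraded isomorphisms (Theorem~\ref{thm:counter}).

\section{Definitions}
\begin{Def}
For $I\subset V$ let $K_I$ be the full subcomplex on $I$; we often write $I$ for $K_I$. A \emph{missing edge} is a pair $\omega$ of non-adjacent vertices, and $X(\omega)$ is the set of their common neighbours. An \emph{$n$-belt} is a chordless cycle of length $n\geq4$. Its missing edges are its \emph{diagonals}. For a vertex $u$, we write $\lk u$ for its link, and $\as u$ for the set of vertices different from and not adjacent to $u$.
\end{Def}

\begin{thm}[Hochster, Baskakov, Buchstaber--Panov; {\cite[\S\S4.5--4.6]{BP}}]\label{thm:BH}
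With coefficients in $\kk$ or $\mathbb Z$,
\[H^*(\ZZ_K)=\bigoplus_{p,\,I}A^p_I(K),\qquad A^p_I(K)=\w H^{p-1}(K_I),\]
where $A_I^p$ has degree $|I|+p$. The product $A^p_I\otimes A^q_J\to A^{p+q}_{I\cup J}$ is zero if $I\cap J\ne\varnothing$. Otherwise it is induced, up to sign, by the inclusion $K_{I\cup J}\subset K_I*K_J$. If $K$ is a $(d-1)$-sphere, the pairing $A^p_I\otimes A^{d-p}_{V\setminus I}\to A^d_V$ is perfect modulo torsion.
\end{thm}

The \emph{bigrading} is given by $p$ and $|I|$. We represent elements of $\w H^0(K_I)$ by locally constant functions on $I$. Let $I\cap J=\varnothing$, and let $C$ be a cycle made of four consecutive arcs that lie alternately in $I$ and $J$ and contain the vertices $v_1\in I$, $v_2$, $v_3$, $v_4$ respectively. For $x\in\w H^0(K_I)$ and $y\in\w H^0(K_J)$, the product rule gives
\begin{equation}\label{eq:eval}
\langle xy,C\rangle=\pm\bigl(x(v_1)-x(v_3)\bigr)\bigl(y(v_2)-y(v_4)\bigr).
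\end{equation}

\begin{Def}
Let $C$ be a cycle of length $3$ or $4$, possibly with chords, in a simplicial $2$-sphere. Cut the sphere along $C$ and reglue the two discs by a transposition of two vertices of $C$, which must be opposite if $C$ has length $4$. The result is again a simplicial $2$-sphere. This operation is a \emph{puzzle move}, and it generates \emph{puzzle equivalence}.
\end{Def}

Bosio describes these moves on the dual simple polytope, cut by a plane. The two descriptions agree, because every cycle is the shadow boundary of some convex realization \cite{Ba}.

\begin{thm}[Bosio {\cite[\S3.2]{Bo}}]\label{thm:Bosio}
Puzzle equivalent $2$-spheres have diffeomorphic moment-angle manifolds.
\end{thm}

Indeed, the manifold is reglued along the product of a torus with $S^5$ or $S^3\times S^3$, by a transposition of complex coordinates which is isotopic to the identity through unitary maps.

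Cutting a $2$-sphere along all $3$-cycles that are not faces expresses it as a connected sum of flag spheres and copies of $\partial\Delta^3$. We call these its \emph{summands}.

We recall some elementary facts about a flag $2$-sphere. Vertex links are belts. The ends of an edge have exactly two common neighbours, its \emph{apexes}, and these form a missing edge. By Alexander duality, the graph is $4$-connected, a separating set of four vertices is a $4$-belt, and the complement of a belt has two components, its \emph{sides}.

If $\omega=\{a,b\}$ is a missing edge with $|X(\omega)|\geq3$, the paths $axb$ with $x\in X(\omega)$ divide the sphere into \emph{sectors}. Call a sector empty if it has no interior vertex. Two vertices of $X(\omega)$ are adjacent exactly when they bound an empty sector. A non-empty sector is bounded by a $4$-belt and has at least two interior vertices. A vertex of $X(\omega)$ has degree $4$ exactly when both adjoining sectors are empty.

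\begin{Def}
A \emph{bipyramid} is the suspension of an $n$-gon, $n\geq4$. If $n\geq5$, the pair of poles is its \emph{axis}. A $4$-belt is \emph{trivial} if it is a vertex link. A flag $2$-sphere $H$ is \emph{hyperbolic} if all its $4$-belts are trivial and it is not a bipyramid. In that case $\Gamma(H)$ denotes the graph induced on the vertices of degree at least $5$. A \emph{frame} of $K$ is an induced subgraph of $K$ isomorphic to $\Gamma(H)$ for some hyperbolic $H$.
\end{Def}

\begin{Def}
A \emph{decomposition} of a flag $2$-sphere $L$ is a tree whose nodes, the \emph{pieces}, are flag $2$-spheres with at least $7$ vertices. Each edge of the tree specifies a vertex of degree $4$, a \emph{marker}, in each of its two pieces, together with an isomorphism between the two links. The markers in a piece must be distinct and pairwise non-adjacent. Finally, $L$ must be the result of deleting the open stars of all markers and gluing along these isomorphisms.
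\end{Def}

The glued links are $4$-belts of $L$, called \emph{cuts}. The unmarked vertices of a piece $P$ span a full subcomplex of $L$, and we say that its subsets \emph{lie in $P$}. Contracting the far side of each cut of $P$ to the corresponding marker gives a simplicial map $L\to P$. A vertex set which meets at most one side of every cut lies in a piece: orient each edge of the tree towards the set, and take a sink. The same remark applies to the summands of a $2$-sphere.

\section{Results}
Our main result is the following classification.

\begin{thm}\label{thm:main}
Let $K$ be a simplicial $2$-sphere, and let $K'$ be a simplicial complex that is not a cone. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $H^*(\ZZ_K;\kk)\cong H^*(\ZZ_{K'};\kk)$ as graded algebras, for some field $\kk$.
\item $H^*(\ZZ_K;\mathbb Z)\cong H^*(\ZZ_{K'};\mathbb Z)$ as graded rings.
\item $K'$ is a $2$-sphere and $\ZZ_{K'}$ is diffeomorphic to $\ZZ_K$.
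\item $K'$ is a $2$-sphere puzzle equivalent to $K$.
\end{enumerate}
\end{thm}

As in \cite{FMW15}, the proof rests on a bijection between the missing edges of $K$ and $K'$. There it comes from comparing annihilators, an argument that fails once $4$-belts are present \cite{E20}. We obtain it by first modifying the isomorphism. We then show that the bijection preserves frames, and that frames and $4$-belts determine the sphere up to puzzle moves. The first three lemmas supply the combinatorics.

\begin{lem}\label{lem:hyp}
Let $H$ be a flag $2$-sphere in which every non-trivial $4$-belt contains a vertex of degree $4$. Then $H$ is a bipyramid or is hyperbolic. If $H$ is hyperbolic, then:
\begin{enumerate}[\rm(a)]
\item each $X(\omega)$ is empty or a path with at most three vertices, and if it has three then the middle one has degree $4$;
\item no $4$-belt contains a vertex of degree $4$, so no two vertices of degree $4$ are adjacent;
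\item each $\as u$ is connected, has at least three vertices, and has no cut vertex;
\item $\as u\cap\as v\neq\varnothing$ whenever $u$ and $v$ are adjacent.
\end{enumerate}
\end{lem}
\begin{proof}
Assume that $H$ is not a bipyramid. Suppose that $|X(\omega)|\geq3$ and that $X(\omega)$ is not a path with three vertices. Some sector is non-empty; let $B$ be its boundary. The other side of $B$ is not a single vertex, since $X(\omega)$ would then be such a path. Thus $B$ is non-trivial and contains a vertex $a$ of degree $4$, which must belong to $\omega$. Now $X(\omega)$ is a subset of the $4$-cycle $\lk a$, so it is the whole cycle. Then all sectors are empty, a contradiction.

In particular $|X(\omega)|\leq3$ for all $\omega$. If a $4$-belt $azby$ had a vertex $z$ of degree $4$, then $X(\{a,b\})$ would contain $y$, $z$ and the two other neighbours of $z$. This proves (b), and it follows that $H$ is hyperbolic. If $X(\omega)$ consisted of two non-adjacent vertices, then $\omega\cup X(\omega)$ would be a non-trivial $4$-belt. This completes the proof of (a).

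The set $\as u$ is a side of $\lk u$, so it is non-empty and connected. For $v\in\as u$, (a) shows that $H^1(\lk u\cup\{v\})$ has rank one. By Alexander duality, $\as u\setminus\{v\}$ is non-empty and connected. Every edge of $\lk u$ has an apex in $\as u$, and by (a) a vertex of $\as u$ is an apex of at most two of them. So $|\as u|=2$ would force both $u$ and one of its neighbours to have degree $4$. This proves (c).

If (d) failed, $\as u$ would be contained in the chordless path $\lk v\setminus\{u\}$, contrary to (c).
\end{proof}

\begin{lem}\label{lem:frame}
Let $H$ be hyperbolic and $\Gamma=\Gamma(H)$.
\begin{enumerate}[\rm(a)]
\item $\Gamma$ is $3$-connected and has no separating triangle.
\item Every edge of $\Gamma$ lies on a belt contained in $\Gamma$.
\item If $\Gamma$ is an induced subgraph of a flag $2$-sphere $L$, then there is a simplicial map $\rho:L\to H$ that is the identity on $\Gamma$ and contracts a side of the $4$-belt $\lk z$ to $z$, for each vertex $z$ of degree $4$ in $H$. These sides partition $V(L)\setminus\Gamma$.
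\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $S\subset\Gamma$ be a triangle or have at most two vertices. If $S$ is a diagonal of $\lk z$ for some $z$ of degree $4$, then $z$ is unique, being the middle vertex of $X(S)$; in that case add $z$ to $S$. The graph $H\setminus S$ is connected. For every remaining vertex of degree $4$, the link lies in $\Gamma$ and stays connected when $S$ is removed. So paths can be diverted around these vertices.

(b) Let $uv$ be an edge of $\Gamma$, with apexes $p,q$ in $H$. Take the long path from $u$ to $v$ in $\lk p$. Replace each vertex $z$ of degree $4$ on it by the vertex opposite to $p$ in $\lk z$. That vertex is not $q$: otherwise $X(\{p,q\})$ would be a path with middle vertex $z$ and adjacent ends $u,v$. We obtain a walk from $u$ to $v$ in $\Gamma$ that avoids $p$, $q$ and the edge $uv$. A shortest such walk forms a belt with $uv$.

(c) By Whitney's theorem, a $3$-connected planar graph has the same face boundaries in all its embeddings in the sphere. So the faces of $\Gamma$ in $L$ are bounded by triangles and by the belts $\lk z$. The triangular faces contain no vertices, since $L$ is flag. Each other face contains one side of its boundary.
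\end{proof}

The fibres of $\rho$ are connected and every edge of $H$ lifts to $L$, so paths lift too.

The next lemma gives the combinatorial counterpart of the torus decomposition of a $3$-manifold. For such decompositions of flag polytopes see Erokhovets \cite{E22}. We prove the form that we need.

\begin{lem}\label{lem:dec}
Every flag $2$-sphere $L$ other than the octahedron has a decomposition into hyperbolic spheres and bipyramids in which no gluing identifies two axes. Such a decomposition has the following properties.
\begin{enumerate}[\rm(a)]
\item Every $4$-belt of $L$ lies in a piece. A $4$-belt lies in two different pieces exactly when they are adjacent and it is their cut.
\item Taking axes is a bijection from the bipyramid pieces to the missing edges contained in at least two $4$-belts of $L$. The $4$-belts lying in such a piece are those containing its axis. If its equator has $s$ markers and $r$ other vertices, then $r\geq3$ and there are $r(r-3)/2+s$ of these belts.
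\item The map $P\mapsto\Gamma(P)$ is a bijection from the hyperbolic pieces to the frames of $L$. The $4$-belts lying in $P$ are those contained in $\Gamma(P)$.
\end{enumerate}
\end{lem}
\begin{proof}
Start with the single piece $L$. Whenever a piece has a non-trivial $4$-belt without markers, cut it there and cap both halves with new markers. The sum of the positive numbers $|V(P)|-6$ does not change, so the process stops. By Lemma~\ref{lem:hyp}, all pieces are then hyperbolic or bipyramids. Two bipyramids glued with matching axes can be merged into one bipyramid. This proves existence.

(a) Suppose that a $4$-belt has vertices $p,q$ on opposite sides of a cut $B$. Its other diagonal $\omega$ lies in $B$. In either of the two pieces glued along $B$, the set $X(\omega)$ contains the marker, the two vertices of $B\setminus\omega$, and a fourth vertex, namely the image of $p$ or $q$. So both pieces are bipyramids with axis $\omega$, which is excluded. Hence every $4$-belt lies in a piece.

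If a $4$-belt lies in two pieces, it equals every cut on the path between them. Two markers of one piece have different links, so this path has only one edge.

(b) The pieces in which a missing edge $\omega$ lies form a subtree, whose edges are the cuts containing $\omega$. In a piece that does not have $\omega$ as its axis, at most one $4$-belt contains $\omega$. Such a piece has degree at most one in the subtree, and if the degree is one then that belt is the cut. Since two pieces with axis $\omega$ are never adjacent, there is at most one of them. If there is none, (a) shows that $\omega$ is in at most one $4$-belt of $L$.

If there is one, all $4$-belts containing $\omega$ lie in it. Conversely, every $4$-belt of this bipyramid contains $\omega$. Those without markers number $\binom r2-(r-s)=r(r-3)/2+s$. As $r\geq s$ and $r+s\geq5$, we have $r\geq3$, and this number is at least $2$.

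(c) Let $\Gamma$ be a frame of $L$, with $\rho:L\to H$ as in Lemma~\ref{lem:frame}. If a $4$-belt $B$ separated two vertices of $\Gamma$, then $\rho(B)$ would separate them in $H$. It would be a trivial $4$-belt, so one of the two vertices would have degree $4$ in $H$. This is false, and therefore $\Gamma$ lies in a piece $P$. The piece is unique because $\Gamma$ is not contained in a cut.

Now apply Lemma~\ref{lem:frame}(c) to $P$. Contracting sides of $4$-belts in a bipyramid gives a bipyramid, so $P$ is hyperbolic. Each belt $\lk z$ is thus trivial in $P$. Its side that maps onto $\as z$ has at least three vertices, so the contracted side is a single vertex. Hence $P\cong H$ and $\Gamma=\Gamma(P)$. The last assertion follows from Lemma~\ref{lem:hyp}(b).
\end{proof}

We turn to the algebra. The following use of maximal tori is familiar from the isomorphism problem for monoid algebras (see \cite[Chapter~5]{BG}).

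\begin{lem}\label{lem:torus}
Suppose that $\kk$ is algebraically closed and that $H^*(\ZZ_K;\kk)$ and $H^*(\ZZ_{K'};\kk)$ are isomorphic graded algebras. Then they can be identified so that the algebra is the direct sum of the intersections $A^p_I(K)\cap A^{p'}_{I'}(K')$.
\end{lem}
\begin{proof}
Take any identification. The graded automorphisms form a linear algebraic group $G$. Let $(a,(b_v))\in\kk^*\times(\kk^*)^V$ act on $A^p_I(K)$ by the scalar $a^p\prod_{v\in I}b_v$. This defines a torus $T\subset G$ whose weight spaces are the $A^p_I(K)$. Similarly $K'$ defines a torus $T'\subset G$. All maximal tori of $G$ are conjugate \cite[11.3]{Borel}. So after changing the identification by an element of $G$, the tori $T$ and $T'$ lie in one maximal torus. They are then simultaneously diagonalizable.
\end{proof}

We must therefore understand the gradings that are compatible with Hochster's decomposition. Let $H$ be hyperbolic, with vertex set $V$. Put $U_I=\w H^0(H_I;\kk)$, and let $W_I\subset H^1(H_I;\kk)$ be spanned by the products $U_J\cdot U_{I\setminus J}$, $J\subset I$. A \emph{weighting} of $H$ is a $\mathbb Z$-grading of every $U_I$ and $W_I$ such that weights add in these products.

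If $P,Q$ are disjoint, non-empty and connected, and no edge joins them, let $(P|Q)\in U_{P\cup Q}$ be the indicator function of $P$. We call such a class a \emph{pair}. It spans $U_{P\cup Q}$, so it has a weight $\lambda(P|Q)$. By \eqref{eq:eval}, $(P|Q)(R|S)\ne0$ if the four sets are disjoint and each of $P,Q$ is joined by an edge to each of $R,S$.

\begin{lem}\label{lem:key}
Let $H$ be hyperbolic. For every weighting of $H$ there are integers $c$ and $t_v$ $(v\in V)$ such that
\begin{equation}\label{eq:key}
\lambda(u|Q)=c+t_u+\sum_{v\in Q}t_v
\end{equation}
for all vertices $u$ and all non-empty connected $Q\subset\as u$. Moreover, each of these pairs has a non-zero product with another pair.
\end{lem}
\begin{proof}
Fix $u$ and put $B=\lk u$. Call $S\subset\as u$ \emph{admissible} if $Q=\as u\setminus S$ is non-empty and connected. By Lemma~\ref{lem:hyp}(c), this holds when $|S|\leq1$.

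For admissible $S$, Menger's theorem gives four disjoint paths $\gamma_1,\dots,\gamma_4$ in $B\cup S$ with the following properties. Only the first vertex $b_i$ of $\gamma_i$ is in $B$, only its last vertex has a neighbour in $Q$, and $b_1,\dots,b_4$ are in cyclic order on $B$. A path may be a single vertex. A cycle through $u,\gamma_2,Q,\gamma_4$ separates $\gamma_1$ from $\gamma_3$, and a cycle through $u,\gamma_1,Q,\gamma_3$ separates $\gamma_2$ from $\gamma_4$. In particular $(\gamma_1|\gamma_3)$ is a pair, and $(u|Q)(\gamma_1|\gamma_3)\neq0$.

\emph{Step 1: passing to the complement.} Let $\alpha\in U_I$ and $\beta\in U_J$ be pairs with $\alpha\beta\neq0$. By Poincar\'e duality, $\alpha\beta z\ne0$ for some homogeneous $z\in U_{V\setminus(I\cup J)}$. Then $\beta z$ spans the one-dimensional space $H^1(H_{V\setminus I})$, so this space has a weight. Let $\kappa(\alpha)$ be this weight plus $\lambda(\alpha)$. It is the sum of the weights of $\alpha,\beta,z$, so $\kappa(\alpha)=\kappa(\beta)$.

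Put $Q^+=(Q\cup\gamma_2\cup\gamma_4)\setminus B$. Consecutive terms of the sequence
\[(u|Q),\quad(\gamma_1|\gamma_3),\quad(u|Q^+),\quad(b_2|b_4),\quad(u|\as u)\]
have non-zero products. Writing $\mu(S)$ for the weight of $H^1(H_{B\cup S})$ and $g(S)=\mu(S)-\mu(\varnothing)$, we conclude that
\begin{equation}\label{eq:g}
\lambda(u|Q)=\lambda(u|\as u)-g(S).
\end{equation}

\emph{Step 2: $g(S)=\sum_{v\in S}g(\{v\})$ for admissible $S$.} Let $|S|\geq2$. We shall find a partition $S=S_1\sqcup S_2$ into non-empty admissible sets and a diagonal $\omega$ of $B$ such that
\begin{itemize}
\item[$(*)$] the two vertices of $\omega$ lie in different components of $\omega\cup S_1$, and the two arcs of $B\setminus\omega$ lie in different components of $(B\setminus\omega)\cup S_2$.
\end{itemize}
Granting this, choose a homogeneous $x\in U_{\omega\cup S_1}$ with different values on the two vertices, and a homogeneous $y\in U_{(B\setminus\omega)\cup S_2}$ with different values on the two arcs. Let $x_0$ span $U_\omega$ and $y_0$ span $U_{B\setminus\omega}$. By \eqref{eq:eval}, none of $xy$, $x_0y_0$, $xy_0$, $x_0y$ vanishes. Hence $\mu(S)+\mu(\varnothing)=\mu(S_1)+\mu(S_2)$, and the claim follows by induction.

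If $|S|=2$, take $S_1$ and $S_2$ to be the two singletons. By Lemma~\ref{lem:hyp}(a), the first condition in $(*)$ excludes at most one diagonal, and the second excludes at most the diagonals through one vertex. Neither excludes anything unless $B$ has a vertex of degree $4$. If $|B|=4$, it has no such vertex. If $|B|\geq5$, at least three diagonals avoid any given vertex. So a suitable $\omega$ exists.

If $|S|\geq3$, take $\omega=\{b_1,b_3\}$. Let $N$ be the set of vertices of $S$ with a neighbour in $Q$. Every component of $S$ meets $N$, and $|N|\geq2$ because $\as u$ has no cut vertex. Give $(\gamma_1\cup\gamma_3)\setminus B$ the colour $1$ and $(\gamma_2\cup\gamma_4)\setminus B$ the colour $2$. Colour the rest of $N$ arbitrarily. Then repeatedly give an uncoloured vertex of $S$ the colour of a coloured neighbour. For the resulting colour classes, $Q\cup S_1$ and $Q\cup S_2$ are connected, so both classes are admissible. The two separating cycles above give $(*)$.

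We can arrange that both colours occur, unless $N$ consists of the last vertices of two paths of the same parity and the other two paths miss $S$. In that case one of the separating cycles misses $S$ and separates the two vertices of $N$. Each component of $S$ then contains just one vertex of $N$. That vertex is a cut vertex of $\as u$ unless it is the whole component. Hence $|S|=2$, contrary to assumption.

\emph{Step 3: $g(\{v\})$ does not depend on $u\in\as v$.} As $\as v$ is connected, it suffices to compare adjacent vertices $u_1,u_2\in\as v$. The apexes $p,q$ of the edge $u_1u_2$ form a diagonal of both links. The path $X(\{p,q\})$ contains $u_1,u_2$ and has at most three vertices, so it does not contain $v$. Thus some homogeneous $x\in U_{\{p,q,v\}}$ has $x(p)\ne x(q)$. Comparing $xy_0$ with $x_0y_0$ as in Step 2, we see that for both $u_1$ and $u_2$ the number $g(\{v\})$ is the weight of $x$ minus $\lambda(p|q)$.

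Denote the common value by $t_v$. By \eqref{eq:g} and Step 2, formula \eqref{eq:key} holds with a constant $c_u$ in place of $c$. Since $\lambda(u|v)=\lambda(v|u)$, we have $c_u=c_v$ for non-adjacent $u,v$. By Lemma~\ref{lem:hyp}(d), all the $c_u$ are equal.
\end{proof}

Write a belt $C$ of $H$ as three consecutive vertices $p,r,q$ and a remaining arc $S$. Then
\begin{equation}\label{eq:belt}
0\ne(p|q)(r|S)\in W_C\quad\text{has weight}\quad 2c+\sum_{v\in C}t_v.
\end{equation}

\begin{cor}\label{cor:01}
If the weighting has only the weights $0$ and $1$, then $c=0$, at most one $t_v$ is non-zero, and a non-zero $t_v$ equals $1$.
\end{cor}
\begin{proof}
Put $\ell=\lambda(u|\as u)$. For $v\in\as u$ we have $\ell-t_v\in\{0,1\}$, so the non-zero $t_v$ with $v\in\as u$ all have the same sign. If there were two of them, a third vertex $x\in\as u$ would give $|\ell-\lambda(u|x)|\geq2$. So every $\as u$ contains at most one vertex of the support of $t$.

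It follows that every vertex has a non-neighbour outside the support. By \eqref{eq:key}, the numbers $c$ and $c+t_u$ therefore lie in $\{0,1\}$. Two vertices $u,v$ of the support cannot be adjacent, by Lemma~\ref{lem:hyp}(d). They cannot be non-adjacent either, since $c+t_u+t_v\notin\{0,1\}$. So the support has at most one vertex. Applying \eqref{eq:belt} to a vertex link that avoids it gives $c=0$.
\end{proof}

\begin{lem}\label{lem:transfer}
Let $K,K'$ be simplicial $2$-spheres with isomorphic graded algebras $H^*(\ZZ_K;\kk)$ and $H^*(\ZZ_{K'};\kk)$. There is a bijection $\omega\mapsto\omega'$ between their missing edges with the following properties.
\begin{enumerate}[\rm(a)]
\item $\omega,\eta$ are the diagonals of a $4$-belt exactly when $\omega',\eta'$ are.
\item Each frame $\Gamma$ of $K$ admits an isomorphism $f$ onto a frame of $K'$ such that $f(\omega)=\omega'$ for all missing edges $\omega\subset\Gamma$. The same holds for the inverse bijection.
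\end{enumerate}
\end{lem}
\begin{proof}
Extend $\kk$ to its algebraic closure and identify the algebras as in Lemma~\ref{lem:torus}. In degree $3$, the summands for $K$ are the lines $A^1_\omega(K)$, and likewise for $K'$. So each line $A^1_\omega(K)$ equals a line $A^1_{\omega'}(K')$, and this defines the bijection. The product $A^1_\omega\cdot A^1_\eta$ is non-zero exactly when $\omega,\eta$ are the diagonals of a $4$-belt. This gives (a).

By Lemma~\ref{lem:frame}(a), a frame $\Gamma=\Gamma(H)$ of $K$ lies in a flag summand $L$. The complex $K_{V(L)}$ is a subcomplex of $L$ with the same graph. So $\rho:L\to H$ induces maps
\[\w H^*(H_J)\to\w H^*(K_{\rho^{-1}J}),\]
which are multiplicative up to sign. Since fibres are connected and paths lift, these maps are bijective on $\w H^0$ and injective on $\w H^1$. We thus identify $U_J$ with $A^1_{\rho^{-1}J}(K)$, and $W_J$ with a subspace of $A^2_{\rho^{-1}J}(K)$.

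For a vertex $v'$ of $K'$, give $A^{p'}_{I'}(K')$ weight $1$ if $v'\in I'$ and weight $0$ otherwise. This is an algebra grading. Every $U_J$ is a graded subspace, and hence so is every $W_J$. We obtain a weighting of $H$ to which Corollary~\ref{cor:01} applies. For $v\in V(H)$, let $F(v)$ be the set of those $v'$ whose weighting has $t_v=1$. These sets are pairwise disjoint. Put $F(Q)=\bigcup_{v\in Q}F(v)$. By \eqref{eq:key},
\[(u|Q)\in A^{p'}_{F(u)\cup F(Q)}(K')\quad\text{for some }p'\geq1.\]
The class $(u|Q)$ has a non-zero product with another pair. This product is not of top degree, so its upper index for $K'$ is at most $2$. Hence $p'=1$, and comparing degrees gives
\[|F(u)|+|F(Q)|=|\rho^{-1}(u)|+|\rho^{-1}(Q)|.\]
Taking $Q=\as u$ and $Q=\as u\setminus\{v\}$, we find $|F(v)|=|\rho^{-1}(v)|$ for all $v$.

In particular $F(v)=\{f(v)\}$ for $v\in\Gamma$, where $f$ is injective. If $\omega=\{u,v\}\subset\Gamma$ is a missing edge, the class $(u|v)$ shows that $f(\omega)=\omega'$. If $C\subset\Gamma$ is a belt, then $K'_{f(C)}$ is therefore a subgraph of the cycle $f(C)$. By \eqref{eq:belt} it has non-zero $H^1$, so it is the whole cycle. By Lemma~\ref{lem:frame}(b), $f$ takes edges to edges. Thus $f$ is an isomorphism onto an induced subgraph of $K'$. The argument is symmetric in $K$ and $K'$.
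\end{proof}

The next lemma lets us treat the summands separately. The moves used in its proof are due to Bosio \cite{Bo}.

\begin{lem}\label{lem:sum}
The puzzle equivalence class of a connected sum $K_1\#K_2$ of $2$-spheres depends only on the classes of $K_1$ and $K_2$.
\end{lem}
\begin{proof}
Moves along the gluing triangle realize all identifications of its vertices. Suppose that $K_2$ is attached at the face $acd$ of $K_1$, and that $bcd$ is the neighbouring face. The move along $acbd$ that transposes $a$ and $b$ carries $K_2$ to the face $bcd$. So the choice of faces does not matter either. Finally, a move of $K_1$ or $K_2$ can be performed along the same cycle in $K_1\#K_2$.
\end{proof}

To allow an arbitrary $K'$ we follow the argument of \cite{FMW15}.

\begin{lem}\label{lem:sphere}
Under condition {\rm(i)} of Theorem~\ref{thm:main}, $K'$ is a $2$-sphere with as many vertices as $K$.
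\end{lem}
\begin{proof}
By theorems of Avramov--Golod and Stanley \cite[\S3.4]{BP}, a complex $K'$ that is not a cone, and for which $H^*(\ZZ_{K'};\kk)$ is a Poincar\'e algebra, is a $\kk$-homology sphere. Let $K'$ have dimension $d-1$ and $m'$ vertices, and let $K$ have $m$ vertices. The top degree gives $m'+d=m+3\geq7$, so $d\geq2$. Degree $3$ shows that $K'$ has $\binom{m-3}2$ missing edges, as $K$ does.

If $d=2$, then $K'$ is an $(m+1)$-gon, which has more. If $d\geq3$, the lower bound theorem for pseudomanifolds \cite{Tay} says that $K'$ has at least $dm'-\binom{d+1}2$ edges. It therefore has at most $\binom{m'-d}2$ missing edges. Since $1\leq m'-d=m+3-2d$, this forces $d=3$. A $2$-dimensional $\kk$-homology sphere is a $2$-sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:Bosio} gives (iv)$\Rightarrow$(iii), and (iii)$\Rightarrow$(ii) is clear. Since $H^*(\ZZ_K;\mathbb Z)$ is torsion free, (ii)$\Rightarrow$(i). Assume (i). By Lemma~\ref{lem:sphere}, $K'$ is a $2$-sphere.

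Define a graph $\GG(K)$ as follows. Its nodes are the frames of $K$ and the missing edges contained in at least two $4$-belts. A $4$-belt \emph{belongs} to a frame if both its diagonals are contained in the frame, and it belongs to a missing edge if that is one of its diagonals. Two nodes are joined if some $4$-belt belongs to both. By Lemma~\ref{lem:frame}(b), a frame is determined by its missing edges. So Lemma~\ref{lem:transfer} gives an isomorphism $\GG(K)\cong\GG(K')$.

Every $4$-belt and every frame lies in a flag summand, and a missing edge lies in at most one summand. Hence $\GG(K)$ is the disjoint union of the graphs $\GG(L)$ over the flag summands $L$. For the octahedron, which has no frames by Lemma~\ref{lem:frame}(c), this graph is a triangle. For any other $L$ it is the tree of Lemma~\ref{lem:dec}. We obtain a bijection $L\mapsto L'$ of flag summands which matches octahedra with octahedra. The number $|V|-3$ is additive under connected sum, so $K$ and $K'$ also have equally many summands $\partial\Delta^3$. By Lemma~\ref{lem:sum}, it remains to show that $L$ and $L'$ are puzzle equivalent when they are not octahedra.

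We have an isomorphism $P\mapsto P'$ between their trees. By Lemma~\ref{lem:dec}(a), a cut $B$ with diagonals $\omega,\eta$ corresponds to the cut $B'$ with diagonals $\omega',\eta'$. We want isomorphisms $h_P:P\to P'$ that match corresponding markers and corresponding diagonals of their links.

If $P$ is hyperbolic, the isomorphism $f:\Gamma(P)\to\Gamma(P')$ preserves faces, by Whitney's theorem. It therefore extends to such an $h_P$.

If $P$ is a bipyramid with axis $\omega$, then $P'$ is a bipyramid with axis $\omega'$. They have the same number $s$ of markers. By Lemmas \ref{lem:dec}(b) and \ref{lem:transfer}(a), they also have the same number $r$ of unmarked vertices on the equator. These vertices divide the equator into $r$ segments, each an edge or a path of length two through a marker. Only the cyclic order of the segments can differ between $P$ and $P'$. If $r=3$, all orders agree up to reflection. If $r\geq4$, let $x,y$ be the outer ends of two neighbouring segments. The puzzle move of $L$ along the belt $\omega\cup\{x,y\}$ that transposes $x$ and $y$ exchanges these two segments. It changes neither the other pieces nor the way diagonals are identified across any cut. After such moves there is an isomorphism $h_P$ matching the markers. It takes axis to axis, so it matches the diagonals too.

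Finally, let $B$ be the cut between $P_1$ and $P_2$. The isomorphisms $B\to B'$ given by $h_{P_1}$ and $h_{P_2}$ match the diagonals in the same way. So they differ by at most two transpositions of opposite vertices. Change the gluing at $B$ by the corresponding puzzle moves. When this has been done at every cut, the maps $h_P$ fit together to give an isomorphism onto $L'$.
\end{proof}

\begin{cor}\label{cor:rigid}
A simplicial $2$-sphere is $B$-rigid if and only if every puzzle move on it produces an isomorphic sphere. In particular, every almost Pogorelov sphere is $B$-rigid.
\end{cor}
\begin{proof}
The first statement follows from Theorem~\ref{thm:main}. In an almost Pogorelov sphere, a cycle of length $3$ or $4$ bounds a triangle, two adjacent triangles, or the star of a vertex. Each permitted transposition extends to an automorphism of that disc.
\end{proof}

We finish by showing that the positive answer to Question~\ref{q:2} does not extend to all dimensions.

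\begin{thm}\label{thm:counter}
There are boundary complexes $K^+,K^-$ of simplicial polytopes such that $H^*(\ZZ_{K^+};\mathbb Z)\cong H^*(\ZZ_{K^-};\mathbb Z)$ as bigraded rings, while $\ZZ_{K^+}$ and $\ZZ_{K^-}$ are not homotopy equivalent.
\end{thm}

The manifolds will be distinguished by $Sq^2$. As in \cite{AG}, we read it from the splitting of Bahri, Bendersky, Cohen and Gitler \cite{BBCG10},
\begin{equation}\label{eq:split}
\Sigma\ZZ_K\simeq\bigvee_{I\ne\varnothing}\Sigma^{|I|+2}K_I.
\end{equation}

\begin{lem}\label{lem:gale}
There are polytopal spheres $K^0,K^1$ of the same dimension on a set $V$ of odd size, and non-empty proper subsets $I_0,I_1\subset V$ of the same size, such that:
\begin{enumerate}[\rm(a)]
\item neither sphere has three pairwise disjoint non-faces;
\item $K^0_{I_0}$ and $K^1_{I_1}$ have the same integral cohomology groups, and so do $K^0_{V\setminus I_0}$ and $K^1_{V\setminus I_1}$;
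\item $Sq^2$ vanishes on $K^0_{I_0}$ and on $K^0_{V\setminus I_0}$, but not on $K^1_{I_1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Y_0$ and $Y_1$ triangulate $S^2\vee S^4$ and $\mathbb CP^2$ with equally many vertices. Following \cite{BM}, embed $Y_0\sqcup Y_1$ in a facet of a simplex, and subdivide the boundary of the simplex stellarly at each missing face of $Y_0\sqcup Y_1$. The result is dual to a simple polytope $R$, and contains $Y_0$ and $Y_1$ as full subcomplexes. Put $n=\dim R+1$.

Choose a finite set $E$ of unit vectors in $\mathbb R^n$ with at least two elements in every open spherical cap of radius $\pi/6$. Let $V$ consist of $E$ and the facets of $R$; we may assume that $|V|$ is odd. Place a small copy of $R$ in an affine hyperplane missing the origin, so that every vector of $E$, viewed as a linear form, has a constant non-zero sign on $R$. Let $\widehat R$ be the cone over $R$, with inward facet normals $\nu_i$. After a small perturbation, any $n$ vectors among $E$ and the $\nu_i$ are independent.

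Fix $\varepsilon\in\{0,1\}$. Define vectors $a_i$, $i\in V$, by taking the elements of $E$, the normals $\nu_i$ for $i\in V(Y_\varepsilon)$, and $-\nu_i$ for the other facets. They are in general position, and every open half-space contains at least two of them. By Gale duality \cite[\S5.4]{Gr}, they define a simplicial polytope of dimension $|V|-n-1$ with vertex set $V$. A set $\sigma$ is a non-face of its boundary $K^\varepsilon$ exactly when some unit vector $y$ has $\langle a_i,y\rangle<0$ for all $i\notin\sigma$.

Among three such vectors $y$, two make an angle of at most $2\pi/3$. An element of $E$ at distance less than $\pi/6$ from their bisector is positive on both. So it belongs to both non-faces. This proves (a).

Let $I=I_\varepsilon$ index the $a_i$ that are positive on the interior of $\widehat R$. Its size does not depend on $\varepsilon$. The open convex cone
\[C=\{y:\langle a_i,y\rangle<0\text{ for all }i\notin I\}\]
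contains that interior, and $0\notin C$. The Alexander dual
\[D=\{G\subset I:I\setminus G\notin K^\varepsilon\}\]
of $K^\varepsilon_I$ is the nerve of the open convex sets $\{y\in C:\langle a_i,y\rangle<0\}$, $i\in I$. Their union is $C\setminus\widehat R$, so $D\simeq C\setminus\widehat R$.

Fix an interior point $p$ of $\widehat R$. For $i\in V(Y_\varepsilon)$, let $C_i$ be the set of $y\in C\setminus\widehat R$ such that the segment $py$ leaves $\widehat R$ through the facet $i$. These sets are given by linear inequalities, so they are convex. They are closed in $C\setminus\widehat R$ and cover it. Their nerve is $Y_\varepsilon$, because exit points lie in $C$, and because $C$ contains the relative interior of each face of $\widehat R$ dual to a simplex of $Y_\varepsilon$. The nerve theorem gives $D\simeq Y_\varepsilon$.

Thus $Y_\varepsilon$ is homotopy equivalent to the complement of $K^\varepsilon_I$ in $S^{|I|-2}$. Also $K^\varepsilon_{V\setminus I}$ is homotopy equivalent to the complement of $K_I^\varepsilon$ in the sphere $K^\varepsilon$. Alexander duality gives (b). It also gives (c), since under Spanier--Whitehead duality $Sq^2$ corresponds to the transpose of $\chi(Sq^2)=Sq^2$.
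\end{proof}

We have no control over the other full subcomplexes of $K^0$ and $K^1$, so we shall make their contributions cancel. Let $\varphi_q(Y)$ be one of the following invariants: the rank of $\w H^q(Y;\mathbb Z)$, its number of cyclic summands of a fixed prime power order, or the rank of $Sq^2$ on $\w H^q(Y;\mathbb Z/2)$. Put
\[\varphi(Y)=\sum_q\varphi_q(Y)t^q,\qquad\Phi(K)=\sum_{\varnothing\neq I\subsetneq V}s^{|I|}\varphi(K_I).\]
Say that a sphere has \emph{trivial products} if $A^p_I\cdot A^q_J=0$ over $\mathbb Z$ whenever $I,J\neq\varnothing$ and $I\cup J\neq V$.

For $j\in\mathbb Z_{\geq0}^V$, let $K(j)$ be the iterated simplicial wedge \cite{BBCG15}. It is obtained by replacing each vertex $i$ by $j_i+1$ copies and each missing face by its full preimage. Put $j(I)=\sum_{i\in I}j_i$. The complex $K(j)$ is homeomorphic to the $j(V)$-fold suspension of $K$, and it is polytopal if $K$ is. Part (b) of the next lemma is a variant of the connected sum formula in \cite{FW}.

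\begin{lem}\label{lem:add}
\begin{enumerate}[\rm(a)]
\item We have
\[\Phi(K(j))=\sum_{\varnothing\ne I\subsetneq V}s^{|I|}(st)^{j(I)}\varphi(K_I).\]
If $K$ is a sphere without three pairwise disjoint non-faces, then $K(j)$ has trivial products.
\item Let $K_1,K_2$ be polytopal $(d-1)$-spheres, $d\geq4$, with $m_1$ and $m_2$ vertices. Then
\[\Phi(K_1\#K_2)-(1+s)^{m_2-d}\Phi(K_1)-(1+s)^{m_1-d}\Phi(K_2)\]
depends only on $\varphi,m_1,m_2,d$. If $K_1$ and $K_2$ have trivial products, so does $K_1\#K_2$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) A full subcomplex containing some but not all copies of a vertex is a cone. The full subcomplex on the preimage of $I$ is the $j(I)$-fold suspension of $K_I$. This gives the formula.

If $K$ has no three pairwise disjoint non-faces, neither has $K(j)$. Suppose that disjoint non-empty vertex sets $I,J$ of $K(j)$ both carry reduced cohomology. They are non-faces, so the complement of $I\cup J$ is a face. If this face is non-empty, then $I\cup J$ is acyclic by Alexander duality.

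(b) Let $K=K_1\#K_2$, let $V_r=V(K_r)$, and let $\sigma=V_1\cap V_2$ be the deleted facet. Put $\bar K=K_1\cup K_2$ and $I_r=I\cap V_r$. For a non-empty proper subset $I\subset V$ there are three cases.
\begin{itemize}
\item If $\sigma\not\subset I$, then $K_I$ is the union of $(K_1)_{I_1}$ and $(K_2)_{I_2}$, which are disjoint or meet in a simplex.
\item If $V_1\subset I$, then $K_I\simeq(K_2)_{I_2}$. The case $V_2\subset I$ is symmetric.
\item Otherwise $K_I$ contains $\partial\sigma$ and misses a vertex on each side of it, so it retracts onto $\partial\sigma$. Hence $\Sigma K_I\simeq S^{d-1}\vee\Sigma\bar K_I$, and $\bar K_I\simeq(K_1)_{I_1}\vee(K_2)_{I_2}$.
\end{itemize}
In each case $\varphi(K_I)$ is the sum of the $\varphi((K_r)_{I_r})$ with $\varnothing\neq I_r\ne V_r$ and of a term depending only on $I,V_1,V_2$. Summing over $I$ gives the formula.

Now let $I,J$ be disjoint and non-empty, with $I\cup J\ne V$. A non-zero product of classes on $K_I$ and $K_J$ would lie in $H^q(K_{I\cup J})$ with $1\leq q\leq d-2$. Both factors then have degree at most $d-3$, so they extend to $\bar K_I$ and $\bar K_J$. The product of the extensions vanishes on each $(K_r)_{I_r\cup J_r}$, because $K_r$ has trivial products and $H^q(K_r)=0$. By the Mayer--Vietoris sequence it is zero.
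\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Take $K^0,K^1$ from Lemma~\ref{lem:gale}, and put $m=|V|$. For $\varepsilon=0,1$, fix a tree $T_\varepsilon$ on $V$ whose colour classes are $I_\varepsilon$ and $V\setminus I_\varepsilon$. For an orientation $o$ of $T_\varepsilon$, let $j^o_i$ be the number of edges pointing to $i$. Call $o$ even or odd according to the parity of $j^o(V\setminus I_\varepsilon)$. With $1_I$ the indicator function of $I$,
\[\sum_o(-1)^o(st)^{j^o(I)}=\prod_{\substack{ab\in T_\varepsilon\\ a\in I_\varepsilon}}\bigl((st)^{1_I(a)}-(st)^{1_I(b)}\bigr).\]
This vanishes unless $I$ is $I_\varepsilon$ or $V\setminus I_\varepsilon$. In those two cases it equals $(st-1)^{m-1}$, since $m$ is odd.

Let $K^+$ be a connected sum of all $K^1(j^o)$ with $o$ an even orientation of $T_1$ and all $K^0(j^o)$ with $o$ an odd orientation of $T_0$. Define $K^-$ with the parities reversed. Each has $2^{m-1}$ summands, all of the same dimension and with $2m-1$ vertices. Connected sums of polytopal spheres are polytopal. By Lemma~\ref{lem:add}, both spheres have trivial products, and for some $e\geq0$,
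\[\Phi(K^+)-\Phi(K^-)=(1+s)^e(st-1)^{m-1}(\Psi_1-\Psi_0),\]
where
\[\Psi_\varepsilon=s^{|I_\varepsilon|}\varphi(K^\varepsilon_{I_\varepsilon})+s^{m-|I_\varepsilon|}\varphi(K^\varepsilon_{V\setminus I_\varepsilon}).\]

When $\varphi$ counts cyclic summands of cohomology, finite or infinite, Lemma~\ref{lem:gale}(b) gives $\Psi_0=\Psi_1$. So $\ZZ_{K^+}$ and $\ZZ_{K^-}$ have isomorphic bigraded cohomology groups. In either ring, the only non-zero products in positive degrees are those of the Poincar\'e pairing, and torsion pairs trivially. Fix a vertex $v$. Modulo torsion, choose bases of the $A^p_I$ with $v\notin I$, and take the dual bases in the complementary summands. The resulting basis consists of dual pairs, and the ranks determine the number of pairs of each bidegree type. Hence the two bigraded rings are isomorphic.

When $\varphi$ is the rank of $Sq^2$, we have $\Psi_0=0$, while $\Psi_1$ is non-zero with non-negative coefficients. So $\Phi(K^+)$ and $\Phi(K^-)$ still differ after setting $s=t$. By \eqref{eq:split}, $\varphi(\ZZ_{K^\pm})=t\,\Phi(K^\pm)|_{s=t}$. Therefore $Sq^2$ has different ranks on the two manifolds in some degree.
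\end{proof}

These spheres have very large dimension. We do not know the least dimension in which cohomological rigidity fails, nor whether it holds for all flag spheres.

\end{document}
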